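\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\sign}{\mathsf{sign}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}

\title{Shorter Seeds for Spherical Caps and\\ Polynomial Threshold Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kothari and Meka constructed a pseudorandom generator (PRG) for spherical caps in $\R^n$ with error $\eps$ and seed-length $O(\log n+\log(1/\eps)\log\log(1/\eps))$. We strengthen their theorem in two ways. First, we replace the factor $\log\log(1/\eps)$ by $\log\log(4+\min\{n/\log(1/\eps),\,1/\eps\})$. The seed-length is then within a factor $O(\log\log n)$ of optimal for every $\eps$, and is optimal for $\eps\le 2^{-\Omega(n)}$. Second, at the cost of a factor $2^{O(d)}$, we fool all polynomial threshold functions of degree $d$, on the sphere and in Gaussian space. For constant $d\ge3$, earlier generators needed seed-length $\eps^{-c}\log n$, and polylogarithmic dependence on $1/\eps$ was known only for $d\le 2$.

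The analysis combines a Taylor formula for rotation-invariant pairs of random vectors with a Cauchy--Schwarz argument that lowers the degree of the test polynomial. For $d=1$ and $\eps=1/\poly(n)$ our seed-length matches that of Kothari and Meka and does not improve it.
\end{abstract}

\section{Introduction}

A \emph{polynomial threshold function} (PTF) of degree $d$ is the indicator of a set $\{x\in\R^n: p(x)\ge0\}$, where $p$ is a real polynomial of degree at most $d$. The PTFs of degree one are the halfspaces, and a halfspace meets the unit sphere $\S^{n-1}$ in a \emph{spherical cap}. These functions occur in circuit complexity, in learning theory and in the rounding of semidefinite programs. We ask for small explicit point sets on which all of them have nearly the right average.

\begin{definition}[PRG for PTFs]
Let $\nu$ be a distribution on $\R^n$. A map $\Gen:\{0,1\}^r\to\R^n$ is a PRG for degree-$d$ PTFs with respect to $\nu$, with error $\eps$ and seed-length $r$, if every polynomial $p$ of degree at most $d$ satisfies
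\[
\Bigl|\Pr_{s\sim\{0,1\}^r}[p(\Gen(s))\ge0]-\Pr_{x\sim\nu}[p(x)\ge0]\Bigr|\le\eps .
\]
It is \emph{explicit} if it is computable in time polynomial in $n$, $2^d$ and $\log(1/\eps)$.
\end{definition}

We take $\nu$ to be the uniform distribution on $\S^{n-1}$ or the standard Gaussian distribution, and we assume $n\ge2$ and $\eps\le1/4$. Already for caps, $r\ge\max\{\log n,\log(1/\eps)\}$. Indeed, fewer than $n$ points lie in a closed hemisphere, and a single point is a cap of measure zero.

For $d=1$, seed-length $O(\log n+\log^2(1/\eps))$ was obtained in \cite{KRS12,MZ13}, and Kane \cite{Kan14} lowered the exponent $2$ to $3/2$. The best bound so far is $O(\log n+\log(1/\eps)\log\log(1/\eps))$, due to Kothari and Meka \cite{KM15}. Their construction of orthogonal designs had a gap, which O'Donnell, Servedio and Paredes \cite{OSP23} repaired.

Much less was known in higher degree. In Gaussian space, Kane gave seed-length $O_{c,d}(\eps^{-c}\log n)$ for every $c>0$ \cite{Kan14}, and $O(\log^6(1/\eps)\log n\log\log(n/\eps))$ for $d=2$ \cite{Kan15}. Seed-length $(d/\eps)^{O(1)}\log n$ was obtained in \cite{KelM22,OSTK21}. To our knowledge, no seed-length polylogarithmic in $n/\eps$ was known for any $d\ge3$. We obtain a nearly optimal one for every constant $d$.

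\begin{theorem}[Main Theorem]\label{thm:main}
For all $n$, $d$ and $\eps$ there is an explicit PRG for degree-$d$ PTFs with respect to the uniform distribution on $\S^{n-1}$, with error $\eps$ and seed-length
\[
2^{O(d)}\cdot\bigl(\log n+\Lambda\cdot\log(1/\eps)\bigr),\qquad
\Lambda=\log\log\Bigl(4+\min\Bigl\{\frac{n}{\log(1/\eps)},\,\frac1\eps\Bigr\}\Bigr).
\]
\end{theorem}

The same bound holds in Gaussian space (Theorem~\ref{thm:gauss}). Since $\Lambda=O(\log\log(1/\eps))$, the theorem contains the main theorem of \cite{KM15} and extends it to every constant degree. It is also new for caps, since $\Lambda=o(\log\log(1/\eps))$ whenever $\log n=(\log(1/\eps))^{o(1)}$. At $\eps=2^{-\sqrt n}$ the seed-length drops from $O(\sqrt n\log n)$ to $O(\sqrt n\log\log n)$. At $\eps=2^{-n}$ it drops from $O(n\log n)$ to the optimal $O(n)$.

The result has two limits. For $\eps=1/\poly(n)$ a factor $\log\log n$ remains, so seed-length $O(\log(n/\eps))$ for all parameters is still open, even for caps. Also, our dependence on $d$ is exponential, so \cite{KelM22,OSTK21} remain better when $d$ is large compared with $\log(1/\eps)$.

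\subsection{Outline of constructions}

Fix $d$, and think of $K$ as a large constant times $\log(1/\eps)$. Like \cite{KM15}, we reduce the dimension in stages. One stage replaces a random direction in $\R^n$ by a random direction in a pseudorandom subspace of dimension $\sqrt{nK}$, at a cost of $O(K+\log n)$ bits. This takes the square root of $n/K$, so about $\log\log(n/K)$ stages bring the dimension down to $O(K)$. There we use a different generator, which needs only $O(K)$ bits. Both parts are analyzed on \emph{polynomial phases} $e^{ip(x)}$, and Fourier inversion then gives threshold functions.

\subsection{Pseudorandom projections and degree reduction}

A halfspace sees a subspace only through one number, the length of the projection of its normal vector. The analysis in \cite{KM15} is accordingly a one-dimensional moment problem. For general PTFs we need another argument.

Let $x$ be a random vector in the subspace, and expand $f=e^{ip}$ in Hermite polynomials. The part of low degree is fooled by moment matching. To control the rest we take a second random vector $y$ in the same subspace. Because the pair $(x,y)$ can be rotated, the rest is an integral of terms
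\[
\E\bigl[f(\sqrt t\,x+\sqrt{1-t}\,G)\,H(G,y)\bigr],
\]
where $G$ is a Gaussian vector and $H$ is a polynomial. We average over $G$ and $y$, and then square. For a truly random subspace the result is tiny. Moreover, the square involves $p$ only through
\[
p(\sqrt t\,x+\sqrt{1-t}\,G)-p(\sqrt t\,x+\sqrt{1-t}\,G'),
\]
which has degree at most $d-1$ in $x$. By induction on $d$, the square is therefore tiny for the pseudorandom subspace too. No structure theorem for polynomials is needed. The size of such structural decompositions was the obstacle to going beyond degree two in \cite{Kan15}.

\subsection{Generators in low dimension}

In dimension $n=O(K)$ we can afford $O(1)$ truly random bits per coordinate, and we can afford to multiply the error by $2^{O(n)}$. We take the fractional parts of the coordinates from a small-bias set on the torus, and the integer parts at random. By Poisson summation this fools all linear phases. A sum of $d$ independent copies then fools phases of degree $d$.

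\subsection{Other related work}

Dimension reduction in stages goes back to Kane, Meka and Nelson \cite{KMN11} and Celis et al.\ \cite{CRSW13}. Implementing the stages with orthogonal designs is the idea of \cite{KM15}, and we use the designs of \cite{OSP23}. Random Gaussian maps were used to reduce the dimension of polynomials in \cite{GKR18}.

Lowering the degree by Cauchy--Schwarz comes from PRGs for polynomials over finite fields \cite{BV10,Lov09,Vio09}. In particular, Section~\ref{sec:sum} is a Gaussian version of Viola's proof. Taylor expansion in a noise parameter was used for PRGs in \cite{CGLLS21}. Second-moment bounds for high-degree parts, and the combination of pseudorandomness with a little true noise, appear in \cite{FK18,HLV18}. The restrictions $v\mapsto f(\sqrt t\,x+\sqrt{1-t}\,v)$ were introduced to this area by Kane \cite{Kan11}. Gopalan, Kane and Meka \cite{GKM18} fooled halfspaces on the hypercube through their characteristic functions, with seed-length $O(\log(n/\eps)(\log\log(n/\eps))^2)$.

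\section{Preliminaries}

We use the following notation.
\begin{enumerate}
\item Logarithms are binary, and $c$ is an absolute constant that may change between occurrences.
\item $|x|$ is the Euclidean norm. $G$ and $G'$ are standard Gaussian vectors, independent of each other and of everything else. For a function $f$, $\|f\|=(\E|f(G)|^2)^{1/2}$.
\item $\cH_j$ is the span of the orthonormal Hermite polynomials $h_\alpha$ of degree $j$. The projection of $f$ to $\cH_j$ is $f^{=j}$, and $f^{<D}=\sum_{j<D}f^{=j}$.
\item $H_j(x,y)=\sum_{\deg h_\alpha=j}h_\alpha(x)h_\alpha(y)$, and $H_{\le D}=\sum_{j\le D}H_j$.
\end{enumerate}

\begin{fact}[Hermite analysis on $\R^n$; see \cite{Jan97}]\label{fact:hermite}\leavevmode
\begin{enumerate}
\item[(a)] $f^{=j}(y)=\E[f(G)H_j(G,y)]$ and $\|H_j(\cdot,y)\|^2=H_j(y,y)$. The latter depends only on $|y|$. Consequently $|f^{=j}(y)|^2\le H_j(y,y)\|f^{=j}\|^2$, and $|q(y)|^2\le H_{\le D}(y,y)\|q\|^2$ if $\deg q\le D$. Also $\E H_{\le D}(G,G)=\binom{n+D}{D}$.
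\item[(b)] For $|\kappa|<1$, $\E f(\kappa y+\sqrt{1-\kappa^2}\,G)=\sum_j\kappa^jf^{=j}(y)$. By Mehler's formula, the convergence is absolute and uniform when $|y|$ and $\|f\|$ are bounded.
\item[(c)] If $h\in\cH_j$ and $y,y'$ are $\alpha$-correlated standard Gaussians, then $\E[h(y)\overline{h(y')}]=\alpha^j\|h\|^2$.
\item[(d)] A real polynomial $q$ of degree at most $D$ has $(\E q(G)^4)^{1/4}\le3^{D/2}\|q\|$.
\end{enumerate}
\end{fact}

\subsection{Cones and phases}

The following class of tests is unaffected by normalization, which makes it convenient for the recursion.

\begin{definition}[Cones]
A \emph{degree-$d$ cone} is a set $\{x:(\sign\,p_1(x),\dots,\sign\,p_4(x))\in S\}$, where the $p_j$ are homogeneous polynomials of degree at most $d$, $\sign\,0=0$, and $S\subseteq\{-1,0,1\}^4$. A random vector $X$ \emph{$\eps$-fools degree-$d$ cones} if $|\Pr[X\in C]-\Pr[G\in C]|\le\eps$ for all such $C$.
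\end{definition}

Cones are invariant under positive scaling. The preimage of a degree-$d$ cone under a linear map is again a degree-$d$ cone.

\begin{definition}[Phases]
$X$ \emph{$\delta$-fools degree-$d$ phases} if $|\E e^{ip(X)}-\E e^{ip(G)}|\le\delta(1+\|p\|)$ for every real polynomial $p$ of degree at most $d$.
\end{definition}

\begin{lemma}[Proved in Appendix~\ref{app:phases}]\label{lem:phases}
There is a constant $c$ such that if $X$ $\delta$-fools degree-$d$ phases and $\delta\le(\eps/cd)^{17d}$, then $X$ $\eps$-fools degree-$d$ cones.
\end{lemma}

\subsection{Orthogonal designs}

A distribution $\D$ on $\SO(n)$ is a \emph{$(K,\lambda)$-design} if $\E_{g\sim\D}[g^{\otimes j}]-\E_{g\sim\mathrm{Haar}}[g^{\otimes j}]$ has operator norm at most $\lambda$ for every even $j\le K$.

\begin{fact}[\cite{OSP23}]\label{fact:design}
Let $n\ge16$ be a power of two. There is a $(K,\lambda)$-design on rational matrices that can be sampled with $O(\log(K/\lambda)+\log\log n)$ bits in time $\poly(n,K,\log(1/\lambda))$.
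\end{fact}

This combines the two theorems stated in Section~1.1 of \cite{OSP23}. The first gives $b=O(\log^2n)$ rational matrices in $\SO(n)$ for which the above operator norm, at $j=2K$, is at most $1-\gamma$, where $1/\gamma=\poly(K)\log n$. The second gives $b\cdot\poly(1/\gamma\lambda)$ explicit words of length $\poly(1/\gamma)\log(1/\lambda)$ in $b$ letters and their inverses. On any $b$ unitaries whose average has norm at most $1-\gamma$, these words have an average of norm at most $\lambda$. One applies this on the orthogonal complement of the invariant tensors. Smaller even tensor powers are subrepresentations of $g^{\otimes 2K}$.

\section{PRGs for PTFs from pseudorandom projections}

In this section we deduce Theorem~\ref{thm:main} from two results that are proved later. The next definition extends the one in \cite{KM15}; our matrices are the transposes of theirs.

\begin{definition}[Pseudorandom projections]
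A random $n\times m$ matrix $P$ is a \emph{$(d,\eps)$-pseudorandom projection} (PRP) if $PG$ $\eps$-fools degree-$d$ cones, where $G$ is a standard Gaussian in $\R^m$.
\end{definition}

\begin{theorem}[See Section~\ref{sec:prp}]\label{thm:prp}
There is an integer $c_0$ with the following property. If $n$ is a power of two, $K\ge c_0^d\log(n/\eps)$ and $\sqrt{nK}\le m<n$, then there is an explicit rational $n\times m$ $(d,\eps)$-PRP with seed-length $O(K)$.
\end{theorem}

\begin{theorem}[See Section~\ref{sec:low}]\label{thm:low}
There is an explicit random vector in $\Q^n$ that $\eps$-fools degree-$d$ cones and has seed-length $2^{O(d)}(n+\log(1/\eps))$.
\end{theorem}

We first build a generator for degree-$d$ cones. We may assume $\eps=2^{-k}$ for an integer $k$. Let $n_0$ be the least power of two that is at least $n$, and put
\[
C=2c_0^d,\qquad K_t=C(k+\log n_t),\qquad \eps_t=\eps/n_t .
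\]
As long as $n_t>16K_t$, let $n_{t+1}$ be the least power of two that is at least $\sqrt{n_tK_t}$. Then $n_{t+1}<2\sqrt{n_tK_t}<n_t/2$. Let $T$ be the first index with $n_T\le16K_T$. The generator makes the following independent choices.
\begin{itemize}
\item For $t<T$, it samples an $n_t\times n_{t+1}$ $(d,\eps_t)$-PRP $P_t$ from Theorem~\ref{thm:prp}.
\item It samples $X_T\in\Q^{n_T}$ from Theorem~\ref{thm:low}, with error $\eps_T$.
\end{itemize}
Its output $V$ consists of the first $n$ coordinates of $P_0P_1\cdots P_{T-1}X_T$.

\begin{claim}\label{claim:cones}
$V$ $\eps$-fools degree-$d$ cones and has seed-length $2^{O(d)}(\log n+\Lambda k)$.
\end{claim}

\begin{proof}
Let $X_t=P_tX_{t+1}$, and suppose that $X_{t+1}$ $\delta$-fools degree-$d$ cones. For fixed $P_t$ the preimage of a cone is a cone, so replacing $X_{t+1}$ by $G$ changes the probability of a cone by at most $\delta$. Hence $X_t$ $(\delta+\eps_t)$-fools degree-$d$ cones. The $n_t$ are distinct powers of two, each at least $2$, so $\sum_t\eps_t\le\eps$. Keeping the first $n$ coordinates is one more linear map. This proves the error bound.

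The seed-length is $2^{O(d)}\sum_{t\le T}(k+\log n_t)$. A term with $\log n_t>k$ is at most $2\log n_t$. If also $t<T$ and $n_t\ge2^{cd}$, for a large constant $c$, then $K_t\le\sqrt{n_t}/4$ and so $n_{t+1}\le n_t^{3/4}$. At most $cd$ indices have $n_t<2^{cd}$. These terms therefore add up to $O(\log n+d^2)$.

A term with $\log n_t\le k$ is at most $2k$, and has $Ck\le K_t\le2Ck$. Put $\rho_t=n_t/(8Ck)$. Then $\rho_{t+1}<\sqrt{\rho_t}$, and the process has stopped once $\rho_t\le2$. The first such $\rho_t$ is at most $\min\{n/k,2^k\}$, so there are $O(\Lambda)$ such terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $V$ from Claim~\ref{claim:cones} with $2d$ in place of $d$. Output $V/|V|$, or a fixed unit vector if $V=0$. Let $\deg p\le d$. Multiplying the homogeneous parts of $p$ by powers of $|x|^2$, we can write $p=A+B$ on the sphere, where $A$ and $B$ are homogeneous of degrees $d$ and $d-1$. For $v\neq0$,
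\[
|v|^d\,p(v/|v|)=A(v)+|v|B(v).
\]
So the signs of $A$, $B$, $A^2-|v|^2B^2$ and $|v|^2$ at $V$ determine whether $p$ is nonnegative at the output. This event is a degree-$2d$ cone, and $G/|G|$ is uniform on the sphere.
\end{proof}

\subsection{PRGs with respect to the Gaussian distribution}

\begin{theorem}\label{thm:gauss}
Theorem~\ref{thm:main} also holds for the standard Gaussian distribution on $\R^n$.
\end{theorem}

\begin{proof}
As in \cite{KM15}, we multiply by an independent radius. Let $U$ be the output of Theorem~\ref{thm:main} with error $\eps/2$. Let $R$ be uniform on rational approximations to equally spaced quantiles of $|G|$, chosen so that the CDFs of $R$ and $|G|$ differ by at most $\eps/(4d+4)$. This takes $O(\log(d/\eps))$ bits. We output $RU$.

For fixed $u$, the set $\{r:p(ru)\ge0\}$ is a union of at most $d+1$ intervals, so replacing $R$ by $|G|$ costs at most $\eps/2$. For fixed $r$, the map $u\mapsto p(ru)$ has degree at most $d$, so replacing $U$ by a uniform unit vector costs at most $\eps/2$. The resulting vector is a standard Gaussian.
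\end{proof}

\section{From rotation invariance to a Taylor formula}

The next lemma bounds the error made by truncating a Hermite expansion. It does not require $x$ to be Gaussian, or even close to Gaussian. For $t\in[0,1)$ and $x\in\R^n$, write
\[
f_{t,x}(v)=f(\sqrt t\,x+\sqrt{1-t}\,v).
\]

\begin{lemma}\label{lem:taylor}
Let $x,y$ be bounded random vectors in $\R^n$ such that $x\cos\theta+y\sin\theta$ has the same distribution for every $\theta$. Let $f:\R^n\to\mathbb{C}$ be bounded and continuous. Then for every integer $J\ge1$,
\[
\bigl|\E f(x)-\E f^{<2J}(x)\bigr|\le J\int_0^1\bigl|\E f_{t,x}^{=2J}(y)\bigr|\,\frac{dt}{1-t}.
\]
\end{lemma}

\begin{proof}
Let $\Phi(t)=\E f(\sqrt t\,x+\sqrt{1-t}\,G)$. This function is continuous on $[0,1]$, and $\Phi(1)=\E f(x)$. Fix $t<1$ and $|\kappa|<1$, and put $t'=t+(1-t)\kappa^2$. By hypothesis, $\sqrt t\,x+\sqrt{1-t}\,\kappa y$ is distributed as $\sqrt{t'}\,x$. Also $(1-t)(1-\kappa^2)=1-t'$. Fact~\ref{fact:hermite}(b) now gives
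\begin{equation}\label{eq:series}
\Phi\bigl(t+(1-t)\kappa^2\bigr)=\E f_{t,x}\bigl(\kappa y+\sqrt{1-\kappa^2}\,G\bigr)=\sum_{j\ge0}\kappa^j\,\E f_{t,x}^{=j}(y).
\end{equation}
Take $t=0$. Then $f_{t,x}=f$, the vector $y$ is distributed as $x$, and the left side is even in $\kappa$. Hence $\E f^{=j}(x)=0$ for odd $j$, and $\Phi(u)=\sum_ju^j\,\E f^{=2j}(x)$ for $u\in[0,1)$. In particular $\Phi$ is analytic there. For general $t$, comparing the coefficients of $\kappa^{2J}$ in \eqref{eq:series} gives
\[
(1-t)^J\,\Phi^{(J)}(t)/J!=\E f_{t,x}^{=2J}(y).
\]
By Taylor's theorem, for $u<1$,
\[
\Bigl|\Phi(u)-\sum_{j<J}u^j\,\E f^{=2j}(x)\Bigr|\le\int_0^u\frac{(u-t)^{J-1}}{(J-1)!}\,|\Phi^{(J)}(t)|\,dt\le J\int_0^1\bigl|\E f_{t,x}^{=2J}(y)\bigr|\,\frac{dt}{1-t}.
\]
Letting $u\to1$ finishes the proof.
\end{proof}

\section{PRPs from orthogonal designs}\label{sec:prp}

We prove Theorem~\ref{thm:prp} by letting $P$ consist of the first $m$ columns of a matrix $g$ drawn from a design $\D$. The analysis uses some additional randomness, which the generator never samples. Let $\Gamma$ be an $n\times m$ matrix of independent standard Gaussians. Let $(z_0,z_1,z_2,z_3)$ be a uniformly random orthonormal tuple in $\R^m$, with $g$, $\Gamma$ and the tuple independent. Define
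\[
B=(\Gamma^{\top}\Gamma)^{1/2},\qquad A=PB,\qquad x=Az_0,\qquad y_j=Az_j\quad(j=1,2,3).
\]
We write $\E$ for expectation when $g\sim\D$, and $\E^*$ when $g$ is Haar distributed. Three properties of this construction will be used.
\begin{enumerate}
\item[(i)] Under $\E^*$, the matrix $A$ is distributed as $\Gamma$, by the polar decomposition and because $m<n$. So $x,y_1,y_2,y_3$ are then independent standard Gaussians.
\item[(ii)] The lengths of $x,y_1,y_2,y_3$ do not depend on $g$.
\item[(iii)] $Bz_0$ is almost surely nonzero, and its distribution is rotation invariant. So $x$ and $PG$ give the same probability to every cone.
\end{enumerate}

\begin{lemma}\label{lem:main}
Let $k\ge d\log n$ be an integer, let $K=256^{d+1}k$, and let $\sqrt{nK}\le m<n$. If $\D$ is a $(K,2^{-K})$-design, then $x$ $2^{-k}$-fools degree-$d$ phases.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:prp}]
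Take $k=\lceil cd^2\log(n/\eps)\rceil$, with $c\ge1$ large enough that Lemma~\ref{lem:phases} applies to $\delta=2^{-k}$. Choose $c_0$ so that $256^{d+1}k\le c_0^d\log(n/\eps)$. By Lemma~\ref{lem:main}, Lemma~\ref{lem:phases} and (iii), $P$ is a $(d,\eps)$-PRP. Fact~\ref{fact:design} gives the seed-length.
\end{proof}

The rest of the section proves Lemma~\ref{lem:main}, and we keep its hypotheses throughout. They imply $n>m>K$. The design property enters only through the next lemma. Put $N_D=\binom{3n+D}{D}$.

\begin{lemma}[Polynomial tests]\label{lem:poly}
Let $u=(x,y_1,y_2)$, and let $q$ be a complex polynomial on $\R^{3n}$ of degree at most $D\le K$. Then
\[
\E|q(u)|^2\le N_D\|q\|^2\qquad\text{and}\qquad|\E q(u)-\E^*q(u)|\le2^{-K}\sqrt{N_D}\,\|q\| .
\]
\end{lemma}

\begin{proof}
The value $H_{\le D}(u,u)$ depends only on $|u|$. By (ii) and (i), its mean is $N_D$ for any distribution of $g$. The first bound follows from Fact~\ref{fact:hermite}(a).

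For the second bound, write $u=gu_0$. Here $u_0$ is the triple obtained when $g=I$, and $g$ acts on each of its three vectors. Since $u_0$ and $-u_0$ have the same distribution, we may discard the odd Hermite components of $q$. As a unitary representation of $\SO(n)$, the space $\cH_j$ on $\R^{3n}$ is the $j$th symmetric power of $\R^n\otimes\R^3$. It therefore embeds in a direct sum of copies of $g^{\otimes j}$. So the polynomial $\tilde q(v)=\E_gq(gv)-\E^*_gq(gv)$ has degree at most $D$ and satisfies $\|\tilde q\|\le2^{-K}\|q\|$. The difference to be bounded is $\E\tilde q(u_0)$. The first bound, with $g=I$, shows that it is at most $\sqrt{N_D}\,\|\tilde q\|$ in absolute value.
\end{proof}

\subsection{Choice of parameters}

For $0\le j\le d+1$ put $\ell_j=256^{d+1-j}k$, so that $\ell_0=K$. For $j\ge1$ let $J_j$ be the least positive integer $J$ with $J\log(n/J)\ge\ell_j$. Since $n>256\,\ell_j$, we have $J_{j}\le\ell_j$. The sequence $J_j$ is nonincreasing. By minimality, $J_j\log(n/J_j)\le\ell_j+\log n\le2\ell_j$.

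Write $J=J_j$ and $\ell=\ell_j$. Using $n/J\ge256$ and $m\ge\sqrt{256Jn}$, we get
\begin{equation}\label{eq:params}
\begin{gathered}
N_{6J}\le\Bigl(\frac{e(3n+6J)}{6J}\Bigr)^{6J}\le\Bigl(\frac nJ\Bigr)^{8J}\le2^{16\ell},\\
9^J\le2^{2\ell},\qquad\Bigl(\frac{2J}m\Bigr)^J\le\Bigl(\frac Jn\Bigr)^{J/2}\le2^{-\ell/2}.
\end{gathered}
\end{equation}

\subsection{Induction on the degree}

For the induction to close, we allow the phase to be multiplied by a polynomial in $y_1,y_2$.

\begin{claim}\label{claim:induct}
Let $0\le j\le d$. For all real polynomials $p$ on $\R^n$ and $q$ on $\R^{2n}$ with $\deg p\le j$ and $\deg q\le4J_{j+1}$,
\[
\bigl|\E[q(y_1,y_2)e^{ip(x)}]-\E^*[q(y_1,y_2)e^{ip(x)}]\bigr|\le2^{-\ell_j/8}\,\|q\|\,(1+\|p\|).
\]
\end{claim}

Lemma~\ref{lem:main} follows from the case $j=d$, $q=1$.

\begin{proof}
For $j=0$ the phase is constant. Lemma~\ref{lem:poly} and \eqref{eq:params} bound the error by $2^{-K+8\ell_1}\|q\|\le2^{-K/8}\|q\|$.

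Let $j\ge1$. Put $J=J_j$, $\ell=\ell_j$, $f=e^{ip}$ and $M=1+\|p\|$, and assume $\|q\|=1$.

\medskip\noindent\emph{Step 1: removing the low-degree part.}
The polynomial $q(y_1,y_2)f^{<2J}(x)$ has degree at most $6J\le K$ and norm at most $1$. By (i), its mean under $\E^*$ equals $\E^*[qf]$. Lemma~\ref{lem:poly} gives
\begin{equation}\label{eq:low}
\bigl|\E[qf^{<2J}]-\E^*[qf]\bigr|\le2^{-K+8\ell}\le2^{-\ell}.
\end{equation}
Now condition on $A,z_1,z_2$. This fixes the value of $q$. The vector $z_0\cos\theta+z_3\sin\theta$ is uniform on the unit sphere of $\{z_1,z_2\}^\perp$ for every $\theta$, so Lemma~\ref{lem:taylor} applies to the pair $(x,y_3)$. Define
\[
\Psi_t=\E\bigl[f_{t,x}^{=2J}(y_3)\bigm|A,z_0,z_1,z_2\bigr].
\]
By Lemma~\ref{lem:poly} and \eqref{eq:params}, $\E q^2\le2^{16\ell_{j+1}}=2^{\ell/16}$. Averaging the conclusion of Lemma~\ref{lem:taylor} against $|q|$ and using Cauchy--Schwarz, we obtain
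\begin{equation}\label{eq:high}
\bigl|\E[qf]-\E[qf^{<2J}]\bigr|\le J\,2^{\ell/32}\int_0^1\bigl(\E|\Psi_t|^2\bigr)^{1/2}\,\frac{dt}{1-t}.
\end{equation}

\medskip\noindent\emph{Step 2: squaring lowers the degree.}
Let $z',z''$ be independent uniform unit vectors in $\{z_0,z_1,z_2\}^\perp$, and let $\alpha=\ip{z'}{z''}$. By rotation invariance, $(z_0,z',z'')$ is distributed as $(z_0,z_1,\alpha z_1+\sqrt{1-\alpha^2}\,z_2)$, where $\alpha$ is now independent of the tuple. Therefore
\begin{equation}\label{eq:square}
\E|\Psi_t|^2=\E\Bigl[f_{t,x}^{=2J}(y_1)\;\overline{f_{t,x}^{=2J}(\alpha y_1+\sqrt{1-\alpha^2}\,y_2)}\Bigr],
\end{equation}
and the same identity holds under $\E^*$. Under $\E^*$, property (i), Fact~\ref{fact:hermite}(c) and $|f|=1$ give
\begin{equation}\label{eq:true}
\E^*|\Psi_t|^2\le\E\alpha^{2J}=\prod_{a=0}^{J-1}\frac{2a+1}{m-3+2a}\le\Bigl(\frac{2J}m\Bigr)^J\le2^{-\ell/2}.
\end{equation}
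By Fact~\ref{fact:hermite}(a), the quantity in brackets in \eqref{eq:square} is the average over $G,G'$ of $\tilde q(y_1,y_2)e^{i\tilde p(x)}$, where
\begin{align*}
\tilde q(y_1,y_2)&=H_{2J}(G,y_1)\,H_{2J}(G',\alpha y_1+\sqrt{1-\alpha^2}\,y_2),\\
\tilde p(x)&=p(\sqrt t\,x+\sqrt{1-t}\,G)-p(\sqrt t\,x+\sqrt{1-t}\,G').
\end{align*}
Fix $\alpha,G,G'$. Then $\deg\tilde q\le4J_j$. The terms of degree $j$ in $x$ cancel, so $\deg\tilde p\le j-1$. Thus the induction hypothesis applies to $\tilde q$ and $\tilde p$, with error factor $2^{-\ell_{j-1}/8}=2^{-32\ell}$.

It remains to bound their norms. H\"older's inequality and Fact~\ref{fact:hermite}(d) give
\[
\|\tilde q\|^2\le81^JH_{2J}(G,G)H_{2J}(G',G'),
\]
so $(\E\|\tilde q\|^2)^{1/2}\le9^JN_{2J}\le2^{18\ell}$. By Fact~\ref{fact:hermite}(c),
\begin{equation}\label{eq:ptilde}
\E_{G,G'}\|\tilde p\|^2=2\sum_{a\le j}(1-t^a)\|p^{=a}\|^2\le2\min\{1,d(1-t)\}\,\|p\|^2 .
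\end{equation}
Averaging the induction hypothesis over $\alpha,G,G'$ and using Cauchy--Schwarz, we find that $\E|\Psi_t|^2$ and $\E^*|\Psi_t|^2$ differ by at most $2^{-32\ell}\cdot2^{18\ell}\cdot2M$. With \eqref{eq:true}, this yields
\begin{equation}\label{eq:a}
\bigl(\E|\Psi_t|^2\bigr)^{1/2}\le b_1:=2^{1-\ell/4}\sqrt M .
\end{equation}

\medskip\noindent\emph{Step 3: a bound for $t$ near $1$.}
Since $J\ge1$, the quantity $\|f_{t,x}^{=2J}\|^2$ is at most the variance of $f_{t,x}(G)$. By Fact~\ref{fact:hermite}(a) and \eqref{eq:ptilde}, for every fixed $x$,
\[
\|f_{t,x}^{=2J}\|^2\le\tfrac12\,\E_{G,G'}|\tilde p(x)|^2\le d(1-t)M^2H_{\le d}(x,x).
\]
Hence $\E|\Psi_t|^2\le d(1-t)M^2\,\E[H_{2J}(y_3,y_3)H_{\le d}(x,x)]$. By (ii), the last expectation may be computed under $\E^*$, where it is at most $N_{2J}(n+1)^d$. Since $d(n+1)^d\le2^{3k}\le2^\ell$, we get
\begin{equation}\label{eq:b}
\bigl(\E|\Psi_t|^2\bigr)^{1/2}\le b_2\sqrt{1-t},\qquad b_2:=2^{9\ell}M .
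\end{equation}

\medskip\noindent\emph{Step 4: integrating.}
By \eqref{eq:a} and \eqref{eq:b}, the integral in \eqref{eq:high} is at most
\[
\int_0^1\min\{b_1,b_2\sqrt u\}\,\frac{du}u=2b_1\Bigl(1+\ln\frac{b_2}{b_1}\Bigr)\le2b_1\bigl(1+7\ell+\sqrt M\bigr)\le36\,\ell\,2^{-\ell/4}M .
\]
Now combine \eqref{eq:low} and \eqref{eq:high}. As $J\le\ell$, the total error is at most $37\ell^2\,2^{-7\ell/32}M$. This is at most $2^{-\ell/8}M$ because $\ell\ge256$.
\end{proof}

\section{Constructing generators in low dimension}\label{sec:low}

This section proves Theorem~\ref{thm:low}. We start from a small-bias distribution on the torus.

\begin{lemma}[Proved in Appendix~\ref{app:torus}]\label{lem:torus}
For $K\ge N$ there is an explicit random rational point $s\in[0,1)^N$, with seed-length $O(K)$, such that $|\E e^{2\pi i\ip as}|\le2^{-K}\|a\|_1$ for every nonzero $a\in\Z^N$.
\end{lemma}

\subsection{Linear phases}

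\begin{lemma}\label{lem:linear}
For $K\ge n$ there is an explicit random vector $W\in\Q^n$, with seed-length $O(K)$, such that $|W|\le c\sqrt K$ always and
\[
\bigl|\E e^{i\ip\xi W}-e^{-|\xi|^2/2}\bigr|\le2^{-K}(1+|\xi|)\qquad\text{for all }\xi\in\R^n .
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be the standard normal density. For $\xi\in\R$, Poisson summation gives
\[
\phi_\xi(s):=\sum_{v\in\Z}\varphi(s+v)e^{i\xi(s+v)}=\sum_{a\in\Z}e^{-(\xi-2\pi a)^2/2}\,e^{2\pi ias}.
\]
The function $\theta=\phi_0$ has mean $1$ on $[0,1)$ and satisfies $|\theta-1|\le1/2$. It is the density of the fractional part of a Gaussian. To reproduce this density exactly from uniform points, we choose between two such points. Let
\[
w(s,s')=\frac{1+\theta(s)-\theta(s')}{2\theta(s)} .
\]
This function is smooth, periodic and nonnegative. It satisfies
\[
w(s,s')\theta(s)+w(s',s)\theta(s')=1\qquad\text{and}\qquad\int_0^1w(s,s')\,ds'=\tfrac12 .
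\]
Let $\mu_{s,s'}$ give mass $w(s,s')\varphi(s+v)$ to $s+v$ and mass $w(s',s)\varphi(s'+v)$ to $s'+v$, for each $v\in\Z$. This is a probability distribution, with characteristic function
\[
F_\xi(s,s')=w(s,s')\phi_\xi(s)+w(s',s)\phi_\xi(s').
\]
The mean of $F_\xi$ over $[0,1)^2$ is $e^{-\xi^2/2}$. Since $w$ is a fixed smooth function, the formula for $\phi_\xi$ shows that the Fourier coefficients of $F_\xi$ satisfy
\[
\sum_{a\in\Z^2}|\widehat{F_\xi}(a)|\le c,\qquad\sum_{a\in\Z^2}|\widehat{F_\xi}(a)|\,\|a\|_1\le c(1+|\xi|).
\]

Draw $(s_1,s_1',\dots,s_n,s_n')$ from Lemma~\ref{lem:torus}, with a large constant multiple $K'$ of $K$ in place of $K$. Given this point, draw the coordinates $W_j\sim\mu_{s_j,s_j'}$ independently. Expanding $\prod_jF_{\xi_j}(s_j,s_j')$ in a Fourier series, we get
\[
\bigl|\E e^{i\ip\xi W}-e^{-|\xi|^2/2}\bigr|\le2^{-K'}c^n\sum_j(1+|\xi_j|)\le2^{-K-1}(1+|\xi|).
\]

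It remains to make the $n$ independent draws with $O(K)$ bits in total. Fix the point on the torus. Each coordinate has $\E e^{W_j^2/4}\le c$, so $|W|\le L:=c\sqrt K$ except with probability $2^{-K-10}$. An outcome is described by $n$ bits and a vector $v\in\Z^n$. If $|W|\le L$, then $\|v\|_1\le\sqrt n\,L+n=O(K)$. Hence only $2^{O(K)}$ outcomes have $|W|\le L$.

Truncate each $\mu_{s_j,s_j'}$ to $|v|\le L+1$ and round its probabilities to $O(K)$ binary digits. With large enough constants, this moves the product distribution by at most $2^{-K-10}$ in statistical distance. Order the outcomes lexicographically, and invert the resulting CDF at a uniformly random $b$-bit number. The inversion can be done one coordinate at a time, in exact arithmetic and in polynomial time. Every outcome receives its probability up to $2^{-b}$, so $b=O(K)$ bits give statistical error at most $2^{-K-8}$. Finally, replace $W$ by $0$ if $|W|>L$. Altogether these changes move each value of the characteristic function by less than $2^{-K-1}$.
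\end{proof}

\subsection{Phases of higher degree}\label{sec:sum}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Let $K=c_1^d\lceil n+\log(1/\eps)\rceil$ for a large constant $c_1$. We output the sum $W^{(1)}+\dots+W^{(d)}$ of $d$ independent copies of the vector $W$ from Lemma~\ref{lem:linear}. The seed-length is $O(dK)$. Cones are invariant under scaling, so it suffices to show that $X=(W^{(1)}+\dots+W^{(d)})/\sqrt d$ fools them.

For the analysis, put $\eta=2^{-K/2}$ and $\tilde W=\sqrt{1-\eta^2}\,W+\eta G$. The characteristic functions of $\tilde W$ and $G$ differ by at most
\[
\sup_\xi\,2^{-K}(1+|\xi|)e^{-\eta^2|\xi|^2/2}\le\beta:=2^{1-K/2}.
\]
Let $S_j$ be the sum of $j$ independent copies of $\tilde W$, and let $G_j$ be the sum of $j$ independent copies of $G$. Define
\[
\delta_j=\sup_{\deg p\le j}\bigl|\E e^{ip(S_j)}-\E e^{ip(G_j)}\bigr| ,
\]
so that $\delta_1\le\beta$. Any sum of at most $d$ independent vectors, each distributed as $\tilde W$ or $G$, lies in the ball $\mathcal B$ of radius $L=cd\sqrt K$ except with probability $2^{-K}$. Since $K/n\ge c_1^d$,
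\[
\omega:=(2\pi)^{-n/2}\,\mathrm{vol}(\mathcal B)\le(eL^2/n)^{n/2}\le2^{K/8}.
\]

Let $1\le j<d$, and let $f=e^{ip}$ with $\deg p\le j+1$. We pass from $S_{j+1}$ to $S_j+G$ and then to $G_{j+1}$.

For the first step, let $\mu$ be the law of $\tilde W$ minus the law of $G$, a signed measure of total variation at most $2$. Put $h(x)=\int f(x+u)\,d\mu(u)$. Then $\E f(S_{j+1})-\E f(S_j+G)=\E h(S_j)$, and
\[
|h(x)|^2=\iint e^{i(p(x+u)-p(x+u'))}\,d\mu(u)\,d\mu(u').
\]
The phases on the right have degree at most $j$ in $x$. Hence
\[
|\E h(S_j)|^2\le\E|h(S_j)|^2\le\E|h(G_j)|^2+4\delta_j .
\]
Define $h_0$ in the same way as $h$, using $f\cdot1_{\mathcal B}$ in place of $f$. By Jensen's inequality and the choice of $\mathcal B$, we have $(\E|(h-h_0)(G_j)|^2)^{1/2}\le2\cdot2^{-K/2}$. The density of $G_j$ is at most $(2\pi)^{-n/2}$, and the Fourier transform of $\mu$ is bounded by $\beta$. So Plancherel's theorem gives $\E|h_0(G_j)|^2\le\beta^2\omega$. It follows that
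\[
|\E f(S_{j+1})-\E f(S_j+G)|\le2\sqrt{\delta_j}+\beta\sqrt\omega+2^{1-K/2}.
\]

For the second step, the characteristic functions of $S_j+G$ and $G_{j+1}$ differ by at most $j\beta e^{-|\xi|^2/2}$ at $\xi$. By Fourier inversion, their densities differ by at most $j\beta(2\pi)^{-n/2}$ everywhere. Integrating over $\mathcal B$ and bounding the tails gives
\[
|\E f(S_j+G)-\E f(G_{j+1})|\le d\beta\omega+2^{1-K}.
\]
Together, the two steps give $\delta_{j+1}\le2\sqrt{\delta_j}+2^{-K/4}$. By induction, $\delta_d\le9\cdot2^{-K/2^{d+1}}$.

Finally we remove the added noise. The vector $S_d/\sqrt d$ is distributed as $\tilde X=\sqrt{1-\eta^2}\,X+\eta G$. Let $\deg p\le d$. Expanding $p$ in Hermite polynomials and using $n\le K$ shows that its coefficients have absolute sum at most $(dK)^{O(d)}\|p\|$. Since $|X|\le c\sqrt{dK}$ and $|\tilde X-X|\le\eta(|X|+|G|)$, the mean value theorem gives
\[
\E|p(\tilde X)-p(X)|\le\eta\,(dK)^{O(d)}\|p\|\le2^{-K/4}\|p\| .
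\]
Thus $X$ $\delta$-fools degree-$d$ phases with $\delta=9\cdot2^{-K/2^{d+1}}$. For large $c_1$, Lemma~\ref{lem:phases} completes the proof.
\end{proof}

\appendix
\section{Deferred proofs}

\subsection{Proof of Lemma~\ref{lem:phases}}\label{app:phases}

We use the inequality of Carbery and Wright \cite{CW01}: if $\deg p\le d$ and $\|p\|=1$, then $\Pr[|p(G)|\le\eta]\le cd\,\eta^{1/d}$.

Given a cone, discard those defining polynomials that are identically zero. Scale the remaining ones, $p_1,\dots,p_r$ with $r\le4$, to have norm $1$. For $\eta\in(0,1/2)$, choose a smooth $\psi:\R\to[0,1]$ that vanishes outside $(0,2/\eta)$, equals $1$ on $[\eta,1/\eta]$, and has $|\psi'''|\le c\eta^{-3}$. Write $\psi(u)=\int\hat\psi(\tau)e^{i\tau u}\,d\tau$. Then $|\hat\psi(\tau)|\le c\min\{\eta^{-1},\eta^{-4}|\tau|^{-3}\}$, so
\[
\int|\hat\psi(\tau)|(1+|\tau|)\,d\tau\le c\eta^{-4}.
\]

For $\sigma\in\{-1,1\}^r$ let $F_\sigma(x)=\prod_j\psi(\sigma_jp_j(x))$. This is an integral of phases $e^{ip}$ with $p=\sum_j\sigma_j\tau_jp_j$, and $1+\|p\|\le\prod_j(1+|\tau_j|)$. Hence $|\E F_\sigma(X)-\E F_\sigma(G)|\le c\delta\eta^{-16}$.

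The function $F_\sigma$ is at most the indicator of the sign pattern $\sigma$. It equals that indicator wherever every $|p_j|$ lies in $[\eta,1/\eta]$. By the Carbery--Wright and Chebyshev inequalities,
\[
\Pr[G\text{ has pattern }\sigma]-\Pr[X\text{ has pattern }\sigma]\le c\bigl(\delta\eta^{-16}+d\eta^{1/d}+\eta^2\bigr).
\]
Patterns with a zero entry have Gaussian probability $0$. So the statistical distance between the two distributions of patterns is at most $16$ times this bound. Taking $\eta=(\eps/c'd)^d$ for a large constant $c'$, and $\delta\le\eta^{17}$, makes the distance at most $\eps$. \qed

\subsection{Proof of Lemma~\ref{lem:torus}}\label{app:torus}

We combine the powering construction of \cite{AGHP92} over several small primes. Take consecutive primes larger than $N^2$ until their product $Q$ exceeds $2^{2K+2}$. These primes are at most $\poly(K)$, so they can be found by trial division, and $\log Q=O(K)$. For each such prime $r$, choose $u_r,v_r\in\{0,\dots,r-1\}$ independently and uniformly. Put
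\[
s_j=\sum_r\frac{u_rv_r^{\,j-1}}r\bmod1\qquad(1\le j\le N).
\]
Averaging over the $u_r$ gives
\[
\E e^{2\pi i\ip as}=\prod_r\Pr\Bigl[\sum_ja_jv_r^{\,j-1}\equiv0\pmod r\Bigr].
\]
Fix $j$ with $a_j\ne0$. If $r$ does not divide $a_j$, the polynomial in $v_r$ is nonzero modulo $r$, so the corresponding factor is at most $N/r\le r^{-1/2}$. The primes that divide $a_j$ have product at most $|a_j|$. The expectation is therefore at most $(|a_j|/Q)^{1/2}\le2^{-K-1}\|a\|_1$. The $Q^2$ choices can be sampled to within statistical distance $2^{-K-2}$ using $O(K)$ bits, which adds at most $2^{-K-1}$ to the bound. \qed

\end{document}
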